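\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{microtype,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\K{{\mathcal K}}
\def\J{{\mathcal J}}

\title{Typical four-genus of prime knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that almost all prime knots are not slice. In fact, almost all prime knots with at most $n$ crossings have topological four-genus larger than $n^{3/10}$. Nevertheless, prime ribbon knots have the same exponential growth rate as all prime knots.
\end{abstract}

\maketitle

\section{Introduction}

Every knot $K\subset S^3$ bounds oriented surfaces in the 4-ball. The least genus of a smooth one is the 4-genus $g_4(K)$; allowing locally flat surfaces gives the topological 4-genus $g_t(K)\leq g_4(K)$. How large are these numbers for a knot drawn at random from the knot tables? For 2-bridge knots, Baader, Kjuchukova, Lewark, Misev and Ray~\cite{BKLMR} showed that the 4-genus is on average negligible compared to the Seifert genus, and they raised the same question for all knots. Cohen, Lowrance, Madras and Raanes~\cite{CLMR} placed the average 4-genus of 2-bridge knots with $n$ crossings between constant multiples of $\sqrt n$ and $n/\log n$ (see also~\cite{BCD}).

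For the class of all prime knots, it does not seem to have been known that the average 4-genus is unbounded, or even that most knots are not slice. The evidence is numerical: Dunfield and Gong~\cite{DG} found about 1.6 million slice knots among the 352 million prime knots with at most 19 crossings. However, tables can be misleading. Belousov and Malyutin~\cite{BM,Ma} proved that the proportion of hyperbolic knots does not tend to one, although nearly all tabulated knots are hyperbolic.

In this paper, we show that the 4-genus of a typical prime knot grows at least like a power of its crossing number. Let $\K_n$ be the set of isotopy classes of oriented prime knots with crossing number at most~$n$. Identifying a knot with its reverse and its mirror image would change all counts by a factor of at most four, and would not affect the results.

\begin{theorem}\label{thm-1}
For all sufficiently large $n$,
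$$\frac{\bigl|\{K\in\K_n \mid g_t(K)\leq n^{3/10}\}\bigr|}{|\K_n|}\leq \exp\bigl(-n^{3/10}\bigr).$$
In particular, topologically slice knots have density zero among prime knots, and the average values of $g_t$ and $g_4$ over $\K_n$ are at least $(1-o(1))\,n^{3/10}$.
\end{theorem}

One might expect slice knots to be exponentially rare. This is false. Let $\mathcal R_n\subset\K_n$ be the subset of ribbon knots.

\begin{theorem}\label{thm-2}
The following two limits exist and are equal:
$$\lim_{n\to\infty}|\mathcal R_n|^{1/n}=\lim_{n\to\infty}|\K_n|^{1/n}.$$
\end{theorem}

Thus the ratio of the 4-genus and the Seifert genus vanishes on a set of knots of full growth rate. Whether its average over $\K_n$ tends to zero, as expected in~\cite{BKLMR}, remains open. We do not expect the exponent $3/10$ to be optimal. No conjecture on the additivity of the crossing number is used below. All we need to know about $|\K_n|$ are the bounds of Ernst and Sumners~\cite{ES} and of Stoimenow~\cite{St}:
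\begin{equation}\label{eq-growth}
2\leq\liminf_{n\to\infty}|\K_n|^{1/n}\leq\limsup_{n\to\infty}|\K_n|^{1/n}\leq\frac{91+\sqrt{13681}}{20}<10.4.
\end{equation}

The classical way to show that a property is rare is to insert small patterns and to count the results (see Kesten~\cite{Ke}, and Chapman~\cite{Ch} for knot diagrams). With a fixed pattern, this gives exponential bounds, which Theorem~\ref{thm-2} rules out. We will instead insert many different knots of logarithmic size, and use the concordance class to find them again. The following two statements measure the gain and the cost of doing so. We write $-J$ for the reversed mirror image of~$J$.

\begin{lemma}\label{lem-1}
There are a constant $C$ and, for all large $s$, a set $\J_s\subset\K_s$ of $4^{s-o(s)}$ knots such that
$$g_t(\pm J_1\#\cdots\#\pm J_u)\geq u/s^C$$
for all distinct $J_1,\ldots,J_u\in\J_s$ and all choices of signs.
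\end{lemma}

\begin{lemma}\label{lem-2}
If $n$ is large and $n^{3/10}\leq k\leq n^{1/2}$, then
$$|\K_{n+k}|\leq 10.4^k\,|\K_n|.$$
\end{lemma}

Choose $s$ with $4^s\approx n$. There are about $(n^2/j)^j$ ways of inserting $j$ knots from $\J_s$ into a typical knot $K\in\K_n$. On knots of small 4-genus, this construction turns out to be nearly injective. It costs about $js$ crossings, which are worth a factor $10.4^{js}<n^{1.69j}$. The gain exceeds the cost as long as $j<n^{0.31}$. We make this precise in the last section. The next section sets up the tools needed to keep knots prime and to recognise what was inserted.

\section{Proof of Theorem~\ref{thm-2}: Prime ribbon knots}

By a \emph{graph} we mean a connected 4-valent graph $\Gamma\subset S^3$, together with a small ball around each vertex, identified with a standard ball containing a flat cross. An \emph{equivalence} of graphs is an orientation-preserving homeomorphism of $S^3$ that respects the graphs and these identifications. We draw graphs by diagrams on $S^2\subset S^3$ with crossings and vertices, and choose identifications that preserve the upward direction.

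A sphere that avoids the vertex balls and meets $\Gamma$ in two points is \emph{trivial} if it bounds a ball meeting $\Gamma$ in an unknotted arc. We call $\Gamma$ \emph{prime} if all such spheres are trivial, and the four-punctured vertex spheres are incompressible to the outside. The second condition follows from the first if no edge is a loop. Indeed, by parity, a compressing disc separates the four punctures into two pairs. It thus yields a twice-punctured sphere, whose triviality exhibits a loop. Prime graphs with one vertex correspond to prime 2-string tangles. Lickorish's innermost disc argument~\cite[Theorem~1]{Li} gives the following fact.
\begin{enumerate}
\item[(i)] Suppose that a knot or a graph is obtained from several prime graphs by removing vertex balls and gluing along the vertex spheres. Then it is prime, and the gluing spheres are incompressible.
\end{enumerate}

Let $\Omega$ be the planar graph formed by the edges of an octahedron. Remove its six vertex balls from $S^3$ and give the edges cone angle~$\pi$. The resulting orbifold is the double of the regular ideal hyperbolic octahedron, with its cusps truncated. In particular, $\Omega$ is prime. A \emph{shell} in a knot $K$ is a copy of this orbifold in $(S^3,K)$ whose six boundary spheres are incompressible.
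\begin{enumerate}
\item[(ii)] A prime knot with $c$ crossings contains a \emph{canonical family} of $O(c)$ disjoint shells, such that every family of disjoint shells is isotopic to a subfamily of it. The homeomorphisms of a shell with its model induce only a bounded number of isotopy classes of identifications of its boundary spheres.
\end{enumerate}
Indeed, shells are hyperbolic pieces of the characteristic splitting of Bonahon and Siebenmann~\cite{BS}, which is unique up to isotopy. Each shell contributes a fixed amount to the Gromov norm of the double branched cover, which has a triangulation with $O(c)$ tetrahedra. The last claim follows from Mostow rigidity.

For a circle $\gamma\subset S^2$, let $S_\gamma\subset S^3$ be a sphere with equator $\gamma$, whose hemispheres lie above and below the diagram. For disjoint circles, we choose disjoint spheres. A homeomorphism between two such spheres is \emph{standard} if it preserves equators and upper hemispheres. A \emph{ring} in a graph diagram is a cycle that is drawn as a circle without crossings, runs straight through its vertices, and whose edges can be deleted without disconnecting the graph.

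\begin{lemma}\label{lem-ring}
Let $\Gamma$ be a graph with a collection of disjoint rings~$\gamma$.
\begin{enumerate}
\item[(a)] A sphere that avoids the vertex balls and meets $\Gamma$ in two points is trivial, or can be isotoped off all the spheres $S_\gamma$.
\item[(b)] An equivalence that maps these rings to rings of a graph $\Gamma'$ can be isotoped to map each $S_\gamma$ to the corresponding sphere by a standard map.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $S^3\setminus\Gamma$ is irreducible, since $\Gamma$ is connected.

(a) If the sphere $S$ meets a ring, then both points lie on that ring. The rest of $\Gamma$ is connected and contains all vertices, so one side of $S$ contains only a subarc of the unknotted ring. Otherwise, $S$ meets the spheres $S_\gamma$ in circles inside their hemispheres. An innermost circle bounds a disc disjoint from $\Gamma$. It does not separate the two points on $S$, since no sphere meets $\Gamma$ exactly once. We can therefore remove it by irreducibility, and repeat.

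(b) Up to isotopy, the equivalence maps a curve running along the top of $\gamma$ to the curve running along the top of $\gamma'$, with $a_e$ twists added around each edge $e$ of $\gamma'$. Both curves bound discs in $S^3\setminus\Gamma'$. Some cycle in $\Gamma'$ contains $e$ and no other edge of $\gamma'$, and linking with it shows $a_e=0$. Hence the equivalence can be made standard near the rings. The images of the hemispheres are then isotopic to the hemispheres of $\Gamma'$, by irreducibility.
\end{proof}

Let $D$ be a diagram of a prime knot $K$. A disc in $S^2$, with boundary transverse to $D$, is \emph{abelian} if the Wirtinger generators of all arcs meeting it coincide in the knot group. Equivalently, the group of the tangle over the disc has cyclic image in the knot group. A circle is \emph{taut} if neither of its two discs is abelian. Since $K$ is prime, a taut circle meets $D$ at least four times. Since the knot group is not cyclic, some crossing $x_0$ has a non-abelian small neighbourhood, and a small circle around $x_0$ is taut. The use of such a crossing to preserve primeness is due to Belousov and Malyutin~\cite{BM}.

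We can add disjoint taut circles to $D$ as rings, by placing a vertex at each intersection point. We can also \emph{cap} a complementary region $R$ of these circles. For this, keep $(D\cap R)\cup\partial R$ and draw a second, concentric circle in each disc of $S^2\setminus R$. Extend the strands radially across it, and join their ends in adjacent pairs. With vertices at all the new intersection points, we get a graph in which all the circles are rings.

\begin{lemma}\label{lem-taut}
Adding a non-empty collection of disjoint taut circles to $D$ gives a prime graph. So does capping any of their complementary regions.
\end{lemma}

\begin{proof}
There are no loops. By Lemma~\ref{lem-ring}, it suffices to consider a twice-punctured sphere $S$ that is disjoint from the spheres of all the rings. If $S$ lies in a cap, it cannot separate the two spheres of the cap, since at least four strands join them. So it bounds a ball containing a subarc of a strand without crossings. Otherwise, we may view $S$ as a sphere meeting $K$ twice. It bounds a ball $B$ that meets $K$ in an unknotted arc. If $B$ contained some $S_\gamma$, then it would contain one side of $S_\gamma$, and $\gamma$ would not be taut. Hence $B$ contains no ring, and $S$ is trivial.
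\end{proof}

Next, we remove vertices without changing the concordance class, following an idea of Kirby and Lickorish~\cite{KL}. We say that a tangle \emph{carries} a knot $J$ if it is ribbon concordant to a crossing or a smoothing with $J$ tied into one string. By twisting the four ends with boundedly many crossings, we can insert it at a vertex \emph{as} either crossing, or as either smoothing. By rotating it, we can choose the string containing $J$, and the direction of~$J$. We will always choose the direction given by the orientation of the ambient knot.

We need two prime tangles that carry the unknot. The first is the pretzel tangle $P$, with two columns of $3$ and $-3$ crossings. A band joining its two upper ends turns it into a smoothing and a split unknot. It has a non-constant Fox 3-colouring that is constant on its four ends. The second is the tangle $Q$ formed by two untwisted parallel strings tied into a square knot. Both are prime, since their double branched covers are irreducible with incompressible boundary~\cite{Li}.

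Rings are removed as follows. Turn all vertices of a ring but one into crossings, with the ring on top. The ring can now be shrunk to a small loop near the last vertex, and smoothing that vertex makes it disappear. We call this \emph{dissolving} the ring.

Given a prime tangle $T$ carrying $J$, we define the \emph{marker} $M(T)$. Remove one vertex ball of $\Omega$, and insert $Q$ as a crossing at the opposite vertex. At the other four vertices, insert $T,P,P,P$ so as to dissolve the equator. Then $M(T)$ is a prime tangle carrying $J$, and its outermost layer is a copy of the model shell. The \emph{plain marker} $M=M(P)$ has the following property.
\begin{enumerate}
\item[(iii)] An unknot cannot meet a ball containing $M$ in exactly one, or exactly both, of the two strings of~$M$.
\end{enumerate}
In the first case, it would pass through $Q$ once and have a square knot summand. In the second case, it would contain $P$ and have a non-constant 3-colouring.

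For $K\in\K_m$, add a taut circle around one crossing to a minimal diagram. This gives a prime graph $\Gamma_K$ with four vertices. Remove the first vertex ball, and insert $M(T),M,M$ at the other vertices, as crossings with the ring on top. We obtain a prime tangle $K*T$ that carries $K\#J$, drawn with at most $m+O(1)$ more crossings than~$T$.

We can now prove Theorem~\ref{thm-2}. Fix $m$, let $u$ be even, and consider the sequences $K_1,\ldots,K_u\in\K_m$ whose second half is a permutation of $-K_1,\ldots,-K_{u/2}$. There are at most $(u+1)^{|\K_m|}$ multisets of $u/2$ knots in $\K_m$. By the Cauchy--Schwarz inequality, the number of these sequences is thus at least $|\K_m|^u(u+1)^{-|\K_m|}$. Close up the tangle
$$K_u*(\cdots*(K_2*(K_1*P))\cdots)$$
by inserting $M$ as a smoothing at the remaining vertex. The result is a prime knot that is ribbon concordant to the ribbon knot $K_1\#\cdots\#K_u$. It lies in $\mathcal R_{u(m+C)}$, for an absolute constant~$C$.

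The $3u+1$ markers used give a subfamily of the canonical family of shells. The graphs $\Gamma_{K_i}$ appear, in their linear order, among the complementary pieces. By (ii), this subfamily and a bounded amount of information per shell determine the sequence. Since the canonical family has $O(um)$ members, each knot arises from at most $(C'm)^{4u}$ sequences, for another absolute constant $C'$. Letting $u$ tend to infinity, we get
$$\liminf_{n\to\infty}|\mathcal R_n|^{1/n}\geq\left(\frac{|\K_m|}{(C'm)^4}\right)^{1/(m+C)}.$$
The upper limit of the right hand side is $\limsup|\K_m|^{1/m}$. Since $\mathcal R_n\subset\K_n$, Theorem~\ref{thm-2} follows.

\section{Proof of Lemma~\ref{lem-1}: Many distant knots}

Let $\Sigma(J)$ be the double branched cover of a knot $J$, and let $p$ be an odd prime. For a character $\chi\colon H_1(\Sigma(J))\to\F_p$, let $\sigma(J,\chi)\in\Q$ be the Casson--Gordon signature $\sigma_1\tau(J,\chi)$ of~\cite{CG}. Characters correspond to Fox $p$-colourings modulo constants. We write $\sigma_J$ for the Levine--Tristram signature function, and use four facts.
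\begin{enumerate}
\item[(iv)] The invariant $\sigma(J,\chi)$ is additive under connected sum, and changes sign when $J$ is replaced by $-J$~\cite{Lit}.
\item[(v)] Take a circle around a crossing, having linking number zero with $J$, and tie the two strands passing through it into a knot $J'$ without twisting. This leaves $H_1(\Sigma(J))$ unchanged, and adds $2\sigma_{J'}(e^{2\pi id/p})$ to $\sigma(J,\chi)$, where $d$ is the difference of the colours at the crossing~\cite[Theorem~2]{Lit}.
\item[(vi)] Suppose that the $p$-primary part of $H_1(\Sigma(J))$ is $\F_p^u$, and let $g=g_t(J)$. Then $|\sigma(J,\chi)+\sigma_J(-1)|\leq4g$ for all $\chi$ in a subspace of dimension at least $u/2-g$.
\item[(vii)] The number $|\sigma(J,\chi)|$ is bounded by a universal polynomial in the crossing number $c$ of $J$, independently of $p$ and~$\chi$.
\end{enumerate}
Fact (vi) is Gilmer's bound~\cite[Theorem~1]{Gi}; the subspace consists of the characters that extend, with values in $\Q/\Z$, over the double branched cover of a surface of genus~$g$. See~\cite[Theorem~7]{Liv} for a formulation in terms of subgroups, and~\cite{FMP} for its use in the locally flat category.

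To see (vii), let $\chi\neq0$. The difference between $\sigma(J,\chi)$ and the Atiyah--Singer invariant $\sigma(\Sigma(J),\chi)$ is at most a constant plus the dimension of the twisted first homology of $\Sigma(J)$, which is $O(c)$ (see the proof of Theorem~3 in~\cite{CG}, and~\cite[Section~3]{FG}). The manifold $\Sigma(J)$ is obtained by integral surgery on a link with $O(c)$ crossings whose linking matrix is a Goeritz matrix~\cite[Section~3]{OS}. Slide one component with non-zero value of $\chi$ on its meridian over each component with value zero. We get a framed link $\mathcal L$ with polynomially many crossings and polynomially bounded linking matrix $\Lambda$, whose meridians have values $0<n_a<p$. By Cimasoni and Florens~\cite[Theorem~6.7]{CF},
$$\sigma(\Sigma(J),\chi)=\sigma_{\mathcal L}(\omega)-\sum_{a<b}\Lambda_{ab}-\operatorname{sign}\Lambda+\frac{2}{p^2}\sum_{a,b}(p-n_a)n_b\Lambda_{ab},$$
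where $\omega_a=e^{2\pi in_a/p}$. The multivariable signature $\sigma_{\mathcal L}(\omega)$ vanishes for unlinks and changes by at most two under a crossing change~\cite{CF}. So every term is polynomially bounded.

We will construct closed braids whose colourings record the braid word, and then use (v) to make these colourings visible in the Casson--Gordon signatures. Fix an even number $h\geq4$; implied constants may depend on it. The braid group $B_{h+1}$ acts on the differences $d_1,\ldots,d_h$ of the colours of adjacent strands: the generator $\sigma_i$ subtracts $d_i$ from $d_{i-1}$ and adds $d_i$ to $d_{i+1}$. This is the usual symplectic representation $\rho\colon B_{h+1}\to\mathrm{Sp}(h,\Z)$.

First, we find many words with distinct images under $\rho$. After changing the signs of suitable coordinates, the generator $\sigma_i^{(-1)^i}$ adds the $i$-th coordinate to both of its neighbours. Its transpose is the operation
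$$y_i\mapsto y_{i-1}+y_i+y_{i+1},\qquad\text{where } y_0=y_{h+1}=0.$$
Apply these operations to $(1,\ldots,1)$, along a sequence $i_1,\ldots,i_L$ with $i_{a+1}\geq i_a-1$ for all~$a$. The resulting vector satisfies $y_i>y_{i-1}+y_{i+1}$ if and only if $i$ occurs in the sequence, and neither $i-1$ nor $i+1$ occurs after the last~$i$. Since the sequence descends only in steps of one, the largest such $i$ is $i_L$. By induction, the vector determines the sequence.

The sequences of length $h$ ending in $1$ are counted by the Catalan number $C_h$, and they can be concatenated freely. For each multiple $L$ of $h$, we thus obtain $C_h^{L/h}\leq4^L$ braid words of length $L$ with distinct matrices. We call them \emph{blocks}. Note that $C_h^{1/h}$ tends to~$4$; this is the growth rate of the locally free semigroup studied in~\cite{VNB}.

Let $L$ be large, and choose a prime $p$ between $100^L$ and $2\cdot100^L$. The matrices of the blocks have entries of absolute value at most $3^L$, so they remain distinct modulo~$p$. Call a vector in $\F_p^h$ \emph{good} if its images under all blocks are distinct. The proportion of other vectors is at most $16^L/p$. For a given sequence of $L$ blocks and a uniformly random vector $z_0$, the successive images $z_0,z_1,\ldots,z_L$ are therefore all good with probability at least $1/2$. Fix a vector $z_0$ for which this holds for at least half of the sequences, and keep only those sequences. Each of them is determined by $z_1,\ldots,z_L$.

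By A'Campo's theorem~\cite{AC}, the image of $\rho$ contains the congruence subgroup of level two. Hence it maps onto $\mathrm{Sp}(h,\F_p)$ and has property~(T). The Cayley graphs of its finite quotients, and of those of any fixed finite extension, thus have logarithmic diameter~\cite{Lu}. In particular, the image $G$ of $B_{h+1}$ in $S_{h+1}\times\mathrm{Sp}(h,\Z/p^2)$ has diameter $O(\log p)=O(L)$.

The braid $\sigma_1^p\sigma_2\cdots\sigma_h$ closes up to the torus knot $T(2,p)$. Choose a conjugate of it that fixes $z_0$. To each of our sequences of blocks, append a word of length $O(L)$ so that the total braid $\beta$ agrees with this conjugate in~$G$. The closure of $\beta$ is a knot. The first homology of its double branched cover is the cokernel of $\rho(\beta)-1$, so its $p$-primary part is $\F_p$. The characters are the multiples $x\chi_0$, for $x\in\F_p$, of the colouring given by~$z_0$.

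After each block, insert $\sigma_i\sigma_i^{-1}$ for $i=1,\ldots,h$. At the first crossing of each of these $hL$ pairs, apply (v) with a right- or left-handed trefoil, and call the result~$J$. The colour differences $v_1,\ldots,v_{hL}$ of $\chi_0$ at these crossings are the coordinates of $z_1,\ldots,z_L$.

Let $f_J$ be the function $x\mapsto\sigma(J,x\chi_0)$ on $\F_p$, minus its mean. Let $\varphi$ be the function $x\mapsto2\sigma_{T(2,3)}(e^{2\pi ix/p})$, minus its mean, and put $\varphi_v(x)=\varphi(vx)$. Then
$$f_J=f_0+\sum_{v_a\neq0}\varepsilon_a\varphi_{v_a},$$
where the signs $\varepsilon_a$ are given by the trefoils and $f_0$ does not depend on them. We take inner products and Fourier coefficients with respect to the uniform probability measure on $\F_p$. Up to an additive constant and a sign, $\varphi$ is four times the indicator function of an interval of length about $p/3$. Therefore $3\leq\|\varphi\|^2\leq4$ and $\sum_k|\hat\varphi(k)|=O(\log p)$.

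As in Bang's lemma~\cite{Ba}, we choose the signs so as to maximise $\|f_J\|$. Then $\|f_J-2\varepsilon_a\varphi_{v_a}\|\leq\|f_J\|$, which gives
\begin{equation}\label{eq-bang}
|\langle f_J,\varphi_{v_a}\rangle|\geq\|\varphi\|^2\geq3\qquad\text{whenever }v_a\neq0.
\end{equation}
In particular, $\|f_J\|\geq1$. By (vii), all the functions $|f_J|$ are bounded by a number $H\geq1$ which, for large $L$, is at most an absolute power of~$L$.

Say that $J$ and $J'$ \emph{conflict} if $\|f_J-F\|<1$ for a function of the form $F(x)=\pm f_{J'}(ax+b)$ with $a\neq0$. This relation is symmetric. Fix $J'$ and one of these at most $2p^2$ functions~$F$. We have $\langle F,\varphi_v\rangle=\sum_{k\neq0}\hat F(kv)\overline{\hat\varphi(k)}$, so
$$\sum_{v\neq0}|\langle F,\varphi_v\rangle|^2\leq\Bigl(\sum_k|\hat\varphi(k)|\Bigr)^2\|F\|^2=O(L^2H^2).$$
Hence only $L^{O(1)}$ elements $v\neq0$ satisfy $|\langle F,\varphi_v\rangle|\geq1$. If $\|f_J-F\|<1$, then by~\eqref{eq-bang} all non-zero $v_a$ are among these. Since the $v_a$ determine the sequence of blocks, $J'$ conflicts with at most $2p^2L^{O(L)}=e^{O(L\log L)}$ of our knots. Choosing greedily, we find at least
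\begin{equation}\label{eq-family}
C_h^{L^2/h}\,e^{-O(L\log L)}
\end{equation}
knots, no two of which conflict.

Consider a sum $\pm J_1\#\cdots\#\pm J_u$ of distinct knots from this family, with topological 4-genus~$g$. By (iv) and (vi), the function $\sum_i\pm f_{J_i}(\chi_i)$ varies by at most $8g$ on a subspace $V\subset\F_p^u$ of dimension $d\geq u/2-g$. Choose a basis $e_1,\ldots,e_d$ of $V$ in echelon form. Let $I_k$ be the set of coordinates at which $e_k$ is the last basis vector with a non-zero entry. These sets are disjoint and non-empty, so at least $(3d-u)/2$ of them have at most two elements.

Write $\chi=\sum x_ke_k$, and choose $x_1,x_2,\ldots$ in turn. At step $k$, the contribution of the coordinates in $I_k$ is a function of $x_k$ with mean zero, and later steps do not affect it. If $|I_k|\leq2$, this function has norm at least one, by the absence of conflicts, and absolute value at most $2H$. Its mean absolute value is then at least $1/(2H)$, so it takes a value $\geq1/(4H)$ and a value $\leq-1/(4H)$. Comparing the result of maximising at every step with that of minimising at every step, we get
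$$8g\geq\frac{1}{2H}\cdot\frac{3d-u}{2}\geq\frac1{2H}\Bigl(\frac u4-\frac{3g}2\Bigr),\qquad\text{hence}\qquad g\geq\frac{u}{70H}.$$

It remains to replace each $J$ by a concordant prime knot. In the closed braid diagram, turn the $hL$ special crossings into vertices, and add a ring around the whole braid word, with $2h+2$ vertices. This graph has no loops, and it is prime by Lemma~\ref{lem-ring}(a). Indeed, a twice-punctured sphere on either side of the sphere of the ring bounds a ball there. This ball meets just one strand of the braid, or one closing arc, in a subarc. The subarc is unknotted, and it contains no vertex, since every vertex involves two strands.

Now dissolve the ring with copies of $P$. At the other vertices, insert the tangles prescribed by (v), which are prime for the same reason as~$Q$. By (i), we obtain a prime knot that is concordant to $J$ and has $L^2+O(L)$ crossings. Given $s$, take $L$ as large as possible so that this number is at most~$s$. Then~\eqref{eq-family} equals $C_h^{s/h}e^{-o(s)}$. Letting $h$ tend to infinity sufficiently slowly with $s$ proves Lemma~\ref{lem-1}.

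\section{Proof of Lemma~\ref{lem-2}: The price of a crossing}

We will cut diagrams into tiles, in the manner of Frederickson~\cite{Fr}. The starting point is the following fact.
\begin{enumerate}
\item[(viii)] A connected planar multigraph with $N\geq100$ vertices and degrees at most four can be split into two connected parts, with at least $N/10$ vertices each, by cutting $O(\sqrt N)$ edges.
\end{enumerate}
If deleting some vertex leaves a component of size between $N/10$ and $9N/10$, we cut off that component. Otherwise, deleting any vertex leaves a component of size greater than $9N/10$. Following these components in the block tree, we find a 2-connected block at each of whose vertices fewer than $N/10$ vertices are attached, counting the vertex itself. Use these numbers as weights on the faces of the dual of the block. Miller's theorem~\cite{Mi} states that a 2-connected plane graph with $O(N)$ vertices, faces of bounded size, and no face of more than two thirds of the total weight has a simple cycle of length $O(\sqrt N)$ with at most two thirds of the weight on either side. The edges dual to this cycle form the required cut.

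Let $n$ be large and $(\log n)^{3/2}\leq r\leq n^{1/2}$. For every $K\in\K_n$, fix a minimal diagram $D$ and a crossing $x_0$ with non-abelian neighbourhood. Apply (viii) repeatedly, until all parts have at most $r$ crossings. Charge the cost of each cut equally to the crossings of the part being cut. Summing a geometric series, we see that $O(n/\sqrt r)$ edges are cut in total. Unless there is only one part, all parts have at least $r/10$ crossings.

The \emph{tiles} are disjoint thin neighbourhoods of the parts in $S^2$. A tile not containing $x_0$ has an \emph{outer circle}, the boundary circle that separates it from $x_0$. The \emph{inside} of a circle is the side not containing $x_0$. Thus a circle is either taut or has an abelian inside.

We call two outer circles $\gamma,\gamma'$ \emph{equivalent} if some self-homeomorphism of $(S^3,K)$, preserving both orientations, maps the inside of $S_\gamma$ to the inside of $S_{\gamma'}$ and is standard on $S_\gamma$. In this case, the diagram inside either circle can be replaced by the diagram inside the other without changing~$K$. As $D$ is minimal, equivalent circles enclose the same number of crossings. In particular, they are not nested.

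\begin{lemma}\label{lem-sites}
There is an absolute constant $\delta>0$ such that, for large $n$, all but $1.5^n$ knots in $\K_n$ have at least $\delta n/r$ tiles whose outer circles are taut and pairwise inequivalent.
\end{lemma}

\begin{proof}
We show that a knot without this property has a short description. Keep the tile containing $x_0$. Go through the other tiles in depth-first order with respect to the nesting of their outer circles, skipping tiles that were already erased. If the inside of the outer circle is abelian, erase it and paint it black. If the outer circle is equivalent to that of a tile kept earlier, erase its inside and record a pointer to that tile, together with the standard map. Otherwise, keep the tile.

By assumption, at most $\delta n+r$ crossings survive. Contracting each erased disc to a vertex gives a connected plane multigraph with $O(\delta n)+o(n)$ edges. The number of such multigraphs is exponential in the number of edges~\cite{Tu}. The same holds if we record orientations, crossing information, black vertices and the edges that were cut. There are $O(n/r)$ pointers, with $n^{O(1)}$ possibilities each, and $r/\log n$ tends to infinity. So there are $e^{O(\delta n)+o(n)}$ descriptions.

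A description determines the knot group. Indeed, a pointer refers to a disc that was completely processed earlier, since equivalent circles are not nested. Replace the pointers, in order, by copies of these discs. We obtain a diagram of $K$ in which only the contents of the black discs are unknown. All black discs are still abelian, because the copying is realised by self-homeomorphisms of $(S^3,K)$. In the Wirtinger presentation, we may thus identify all generators that meet a given black disc. The relations inside it become trivial, and the remaining presentation can be read off the description.

A prime knot is determined by its group, up to reversal and mirror image~\cite{GL,Wh}. The lemma follows by choosing $\delta$ small.
\end{proof}

We call the at most $1.5^n$ knots excluded by Lemma~\ref{lem-sites} \emph{exceptional}. For any other knot, take the tiles given by the lemma, and fill in those of their holes that are abelian discs. We obtain disjoint regions, all of whose boundary circles are taut. Together they contain at most $n$ crossings, and their boundaries meet $D$ in $O(n/\sqrt r)$ points. Discarding at most half of them, we arrive at the following statement.
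\begin{enumerate}
\item[(ix)] The diagram of a non-exceptional knot contains at least $\delta n/(2r)$ disjoint regions with taut boundary circles and pairwise inequivalent outer circles. Each contains between $r/10$ and $O(r)$ crossings, and its boundary meets $D$ in $O(\sqrt r)$ points.
\end{enumerate}

We also need to count graphs by means of knots.
\begin{enumerate}
\item[(x)] Consider sequences of prime graphs, each with at least two vertices, whose diagrams have in total at most $c$ crossings and at most $v$ vertices, the latter being numbered. Up to equivalence, there are at most $|\K_{c+O(v)}|\,(c+v)^{O(v)}$ such sequences.
\end{enumerate}
To see this, glue a copy of $\Omega$ to every vertex. Let the last vertex of each graph and the first vertex of the next graph share one copy, glued to them along two opposite vertices. The result is a connected graph. Insert $P$ at all remaining vertices, twisted so as to follow an Euler circuit. By (i), this gives a prime knot with $c+O(v)$ crossings. By (ii), the knot leaves $O(c+v)$ possibilities for each original vertex sphere and its identification. These data determine the graphs, which proves~(x).

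Now let $n^{3/10}\leq k\leq n^{1/2}$, and apply (ix) to $\K_{n+k}$ with $r=n^{1/10}$. Given a non-exceptional knot, select regions one by one until they contain at least $k+kr^{-1/4}$ crossings. They then contain $k+o(k)$ crossings, and their boundaries meet $D$ in $O(k/\sqrt r)$ points. Cap the selected regions, and cap the components of their complement. By Lemma~\ref{lem-taut}, we obtain two sequences of prime graphs, with $v=O(k/\sqrt r)$ vertices. The first has $k+o(k)$ crossings, and the second has at most $n-kr^{-1/4}$ crossings. Note that $n^{O(v)}=e^{o(k)}$. By (x), there are at most $|\K_{k+o(k)}|e^{o(k)}$ possibilities for the first sequence, and at most $|\K_n|e^{o(k)}$ for the second.

In addition, record which cycles are the boundary rings, on which side their caps lie, and how their vertices were matched before cutting. There are $v^{O(v)}=e^{o(k)}$ possibilities for this. If two knots give the same data, then by Lemma~\ref{lem-ring}(b) the equivalences can be made standard on the cutting spheres. They then fit together, so the two knots agree up to orientation. Using~\eqref{eq-growth}, we conclude that for large~$n$,
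$$|\K_{n+k}|\leq1.5^{n+k}+|\K_n|\,|\K_{k+o(k)}|\,e^{o(k)}\leq10.4^k\,|\K_n|.$$

\section{Proof of Theorem~\ref{thm-1}: Typical 4-genus}

Let $r=(\log n)^{3/2}$ and $j=\lfloor n^{0.305}\rfloor$. Let $\mathcal B$ be the set of non-exceptional knots $K\in\K_n$ with $g_t(K)\leq n^{3/10}$. By (ix), the fixed diagram of such a knot has $m=n^{1-o(1)}$ disjoint, taut, pairwise inequivalent outer circles, each meeting it in $O((\log n)^{3/4})$ points. We call these circles \emph{sites}.

For $J\in\J_s$, consider the \emph{loaded marker} $M_J=M(J*P)$. It carries $J$ and has at most $s+O(1)$ crossings. Define the \emph{weight} of a marker as the maximal number of disjoint shells in it. This is a homeomorphism invariant, of size $O(s)$. Since $M_J$ properly contains plain markers, its weight exceeds that of~$M$. Homeomorphisms of tangles are understood to preserve the orientation of the ball. The strings of $M_J$ determine the concordance class of $J$ up to reversal, so by Lemma~\ref{lem-1} at most two members of $\J_s$ have homeomorphic markers.

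We can therefore choose $s=(1+o(1))\log_4n$ and a set $\J\subset\J_s$ of $\lceil n\log n\rceil$ knots whose markers are pairwise non-homeomorphic and all have the same weight.

Take $K\in\mathcal B$, choose $j$ of its sites, and add them as rings. By Lemma~\ref{lem-taut}, this gives a prime graph $\Gamma$. Dissolving all rings with plain markers gives a prime knot $K^0$, with at most $2n$ crossings. Call a ball \emph{marked} if it is the union of a shell of the canonical family and five of its six complementary balls. By (ii), $K^0$ has $O(n)$ marked balls.

Assign distinct knots $J\in\J$ to the chosen sites, such that no $M_J$ is homeomorphic to a marked ball of $K^0$. There are at least $n^j$ ways of doing so. Let $\mathcal S\subset\J$ be the set of assigned knots. On each ring, replace the plain marker that was inserted as a smoothing by the assigned loaded marker. We obtain a prime knot $K'$, which is concordant to the sum of $K$ and the knots in~$\mathcal S$. It lies in $\K_{n+k}$, where
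$$k=j\bigl(s+O((\log n)^{3/4})\bigr)=(1+o(1))\,j\log_4n.$$
The number of inputs of this construction is at least
\begin{equation}\label{eq-inputs}
|\mathcal B|\binom mj n^j\geq|\mathcal B|\,n^{(1.695-o(1))j}.
\end{equation}

We claim that each knot $K'$ arises from at most $n^{o(j)}$ inputs. Fix $K'$ and its canonical family of shells. For any input that yields $K'$, the vertex balls of $\Gamma$ are marked balls, after an isotopy. Two distinct marked balls are disjoint, or nested, or cover $S^3$. If they are nested, the inner one has smaller weight.

First, we recover $\mathcal S$. This is the only place where the 4-genus of $K$ enters. If two inputs with sets $\mathcal S_1,\mathcal S_2$ yield $K'$, then the sum of the knots in $\mathcal S_1\setminus\mathcal S_2$ and the inverses of those in $\mathcal S_2\setminus\mathcal S_1$ has topological 4-genus at most $2n^{3/10}$. By Lemma~\ref{lem-1},
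$$|\mathcal S_1\,\triangle\,\mathcal S_2|\leq2n^{3/10}s^C=o(j).$$
So there are $n^{o(j)}$ possibilities for $\mathcal S$. Fix one of them.

Second, we locate the loaded markers. For $J\in\mathcal S$, the inserted copy of $M_J$ is the only marked ball of $K'$ homeomorphic to $M_J$. Indeed, another one, say $Y$, would have the same weight as each inserted loaded marker, so it could not be nested with any of them. It could not cover $S^3$ together with one of them either, since it would then contain the others. Thus $Y$ would be disjoint from all of them, and would also be present in $K^0$. Its shell would still have incompressible boundary there, since a compressing disc could be pushed off the incompressible vertex spheres. This contradicts the choice of~$\mathcal S$.

Third, we locate the other vertices. Let $Y$ be a marked ball homeomorphic to $M$, whose boundary meets an edge of a ring~$\gamma$. Then $Y$ is a vertex ball. Otherwise, it would contain no vertex ball, by weight. It would then meet the unknot $\gamma$ in one or both of its strings, contradicting~(iii). We can therefore find the vertices of a ring one after the other. We leave its loaded marker through a suitable end, follow the knot to the next marked ball homeomorphic to $M$, pass through it, and continue.

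By (ii), choosing the starting ends, the lengths of the rings and the identifications of all vertex spheres leaves
$$\exp\bigl(O(j(\log n)^{3/4})\bigr)=n^{o(j)}$$
possibilities. These choices determine $\Gamma$ up to equivalence, together with its rings, their insides and their assigned knots. Deleting the rings gives $K$, and hence its fixed diagram and its sites. By Lemma~\ref{lem-ring}(b), the site assigned to each $J\in\mathcal S$ is determined up to equivalence. Since the sites are pairwise inequivalent, the whole input is determined. This proves the claim.

We now combine the claim with~\eqref{eq-inputs} and Lemma~\ref{lem-2}. As $\log_410.4<1.69$, we get
$$|\mathcal B|\,n^{(1.695-o(1))j}\leq n^{o(j)}\,10.4^k\,|\K_n|\leq n^{(1.69+o(1))j}\,|\K_n|.$$
Adding the exceptional knots and using~\eqref{eq-growth}, we obtain for all large $n$:
$$\frac{\bigl|\{K\in\K_n\mid g_t(K)\leq n^{3/10}\}\bigr|}{|\K_n|}\leq n^{-j/250}+\frac{1.5^n}{|\K_n|}\leq\exp\bigl(-n^{3/10}\bigr).$$

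\begin{thebibliography}{99}

\bibitem{AC} N.~A'Campo: \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv.~54 (1979), 318--327.

\bibitem{BKLMR} S.~Baader, A.~Kjuchukova, L.~Lewark, F.~Misev, A.~Ray: \emph{Average four-genus of two-bridge knots}, arXiv:1902.05721.

\bibitem{BCD} C.~Baker, M.~Cohen, H.~Dam, R.~Felber, N.~Madras, R.~Saha, D.~Thackrah: \emph{A central limit theorem for the signatures of 2-bridge knots}, arXiv:2604.21107.

\bibitem{Ba} T.~Bang: \emph{A solution of the ``plank problem''}, Proc. Amer. Math. Soc.~2 (1951), 990--993.

\bibitem{BM} Y.~Belousov, A.~Malyutin: \emph{Hyperbolic knots are not generic}, arXiv:1908.06187.

\bibitem{BS} F.~Bonahon, L.~C.~Siebenmann: \emph{The characteristic toric splitting of irreducible compact 3-orbifolds}, Math. Ann.~278 (1987), 441--479.

\bibitem{CG} A.~J.~Casson, C.~McA.~Gordon: \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math.~62, Birkh\"auser, 1986, 181--199.

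\bibitem{Ch} H.~Chapman: \emph{Asymptotic laws for random knot diagrams}, J. Phys. A~50 (2017), 225001.

\bibitem{CF} D.~Cimasoni, V.~Florens: \emph{Generalized Seifert surfaces and signatures of colored links}, Trans. Amer. Math. Soc.~360 (2008), 1223--1264.

\bibitem{CLMR} M.~Cohen, A.~M.~Lowrance, N.~Madras, S.~Raanes: \emph{Average signature and 4-genus of 2-bridge knots}, arXiv:2406.17738.

\bibitem{DG} N.~M.~Dunfield, S.~Gong: \emph{Ribbon concordances and slice obstructions: experiments and examples}, preprint, 2025.

\bibitem{ES} C.~Ernst, D.~W.~Sumners: \emph{The growth of the number of prime knots}, Math. Proc. Cambridge Philos. Soc.~102 (1987), 303--315.

\bibitem{FMP} P.~Feller, A.~N.~Miller, J.~Pinz\'on-Caicedo: \emph{A note on the topological slice genus of satellite knots}, arXiv:1908.03760.

\bibitem{FG} V.~Florens, P.~M.~Gilmer: \emph{On the slice genus of links}, Algebr. Geom. Topol.~3 (2003), 905--920.

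\bibitem{Fr} G.~N.~Frederickson: \emph{Fast algorithms for shortest paths in planar graphs, with applications}, SIAM J. Comput.~16 (1987), 1004--1022.

\bibitem{Gi} P.~M.~Gilmer: \emph{On the slice genus of knots}, Invent. Math.~66 (1982), 191--197.

\bibitem{GL} C.~McA.~Gordon, J.~Luecke: \emph{Knots are determined by their complements}, J. Amer. Math. Soc.~2 (1989), 371--415.

\bibitem{Ke} H.~Kesten: \emph{On the number of self-avoiding walks}, J. Math. Phys.~4 (1963), 960--969.

\bibitem{KL} R.~C.~Kirby, W.~B.~R.~Lickorish: \emph{Prime knots and concordance}, Math. Proc. Cambridge Philos. Soc.~86 (1979), 437--441.

\bibitem{Li} W.~B.~R.~Lickorish: \emph{Prime knots and tangles}, Trans. Amer. Math. Soc.~267 (1981), 321--332.

\bibitem{Lit} R.~A.~Litherland: \emph{Cobordism of satellite knots}, in: Four-manifold theory, Contemp. Math.~35, Amer. Math. Soc., 1984, 327--362.

\bibitem{Liv} C.~Livingston: \emph{Signed clasp numbers and four-genus bounds}, arXiv:2206.10432.

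\bibitem{Lu} A.~Lubotzky: \emph{Discrete groups, expanding graphs and invariant measures}, Progr. Math.~125, Birkh\"auser, 1994.

\bibitem{Ma} A.~Malyutin: \emph{On the question of genericity of hyperbolic knots}, arXiv:1612.03368.

\bibitem{Mi} G.~L.~Miller: \emph{Finding small simple cycle separators for 2-connected planar graphs}, J. Comput. System Sci.~32 (1986), 265--279.

\bibitem{OS} P.~Ozsv\'ath, Z.~Szab\'o: \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math.~194 (2005), 1--33.

\bibitem{St} A.~Stoimenow: \emph{On the number of links and link polynomials}, Q. J. Math.~55 (2004), 87--98.

\bibitem{Tu} W.~T.~Tutte: \emph{A census of planar maps}, Canad. J. Math.~15 (1963), 249--271.

\bibitem{VNB} A.~M.~Vershik, S.~Nechaev, R.~Bikbov: \emph{Statistical properties of locally free groups with applications to braid groups and growth of random heaps}, Comm. Math. Phys.~212 (2000), 469--501.

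\bibitem{Wh} W.~Whitten: \emph{Knot complements and groups}, Topology~26 (1987), 41--44.

\end{thebibliography}

\end{document}
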